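\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\newcommand{\gc}{\gtrsim}

\begin{document}
\title[Maximal operators over arbitrary families]{$L^p\to L^q$ bounds for maximal operators\\ over arbitrary families of curved hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma_\tau$ be a nondegenerate smooth family of curved hypersurfaces in $\R^d$, $d\ge2$, such as all spheres or all ellipsoids. For every compact set $T$ of parameters and $p\le (d+1)/d$ we determine, up to the boundary, when the maximal average over $\tau\in T$ maps $L^p$ to $L^q$. The answer is not decided by the Minkowski and Assouad dimensions of $T$. It is given by the box dimension of a typical projection of $T$ to a line. The proof rests on a Szemer\'edi--Trotter type estimate for well spaced curved hypersurfaces.
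\end{abstract}
\maketitle

\section{Introduction and statement of results}
Let $d\ge2$ and let $\Sigma_\tau=\{y\in\R^d:\Phi(y,\tau)=0\}$, with $\tau$ in an open subset of $\R^m$. Put
\[
A_\tau f(x)=\int_{\Sigma_\tau}f(x-y)\chi(y,\tau)\,d\sigma(y),
\]
where $\sigma$ is surface measure, $\Phi$ and $\chi\ge0$ are smooth, and $\chi$ vanishes for large $|y|$. We assume throughout that on the support of $\chi$ the hypersurfaces satisfy $\nabla_y\Phi\ne0$ and have nonvanishing Gaussian curvature. The main examples are the spheres $|y-u|=t$, with $\tau=(u,t)$, and the ellipsoids. For a nonempty compact set $T$ of parameters and continuous $f$ let
\[
M_Tf(x)=\sup_{\tau\in T}|A_\tau f(x)|.
\]
We ask how the $L^p\to L^q$ bounds for $M_T$ depend on $T$.

Much is known for concentric spheres with radii in $E\subset[1,2]$. Let $\beta=\dim_ME$ be the upper Minkowski dimension. Seeger, Wainger and Wright \cite{sww} found the critical exponent $1+\frac{\beta}{d-1}$ for $p=q$. Anderson, Hughes, Roos and Seeger \cite{ahrs} proved $L^p\to L^q$ bounds in a quadrangle whose shape also involves the Assouad dimension of $E$; see \cite{rs} and the survey \cite{survey} for later work. The side of this quadrangle nearest to $L^1$ corresponds to the condition
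\begin{equation}\label{main}
\frac{1-\beta}{q}+d-1>\frac dp .
\end{equation}
There one may replace the supremum by a sum over a $\delta$-net of radii. Nothing is lost, because concentric annuli are disjoint.

With several parameters the annuli overlap, and the results known to us are of two kinds. Some concern full parameter sets, as for the strong spherical maximal function \cite{chen}. Others give sufficient conditions in terms of $s=\dim_MT$. For translates of the unit sphere, Chang, Dosidis and Kim \cite{cdk} prove $L^p$ bounds for $p>1+\frac{s}{d-1}$ when $s<1$, and show that this is optimal for the class of all sets of dimension $s$. For $s>1$ their range lies above $\frac d{d-1}$. These results do not give the exponent of an individual set. It turns out that a different dimension does.

\medskip
\noindent{\it Definition.} (i) Let $\cH_\delta(T)$ be the infimum of $\sum_\nu r_\nu$ over all finite covers of $T$ by closed balls of radii $r_\nu\ge\delta$, and let
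\[
\dim^1T=\limsup_{\delta\to0}\frac{\log(\cH_\delta(T)/\delta)}{\log(1/\delta)} .
\]
(ii) The family is {\it effective} if for each $\tau$ there is a point $y\in\Sigma_\tau$ with $\chi(y,\tau)>0$ at which no function $v\cdot\partial_\tau\Phi|_{\Sigma_\tau}$, $v\ne0$, vanishes to infinite order.
\medskip

The number $\dim^1T$ is the one-dimensional box dimension profile of Falconer and Howroyd \cite{fh,howroyd}, that is, the upper Minkowski dimension of the projection of $T$ to almost every line (see \S\ref{dimsec}). It is at most $\min\{1,\dim_MT\}$, and it equals $\dim_MT$ when $T$ lies on a line. For connected real analytic hypersurfaces with $\chi>0$ on them, effectiveness only says that the parametrization has no infinitesimal redundancy. Spheres and ellipsoids, with their usual parameters, form effective families.

\begin{thm}\label{upper}
Let $\beta=\dim^1T$, $1<p\le\frac{d+1}d$ and $q\ge p$. If \eqref{main} holds, then
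\[
\|M_Tf\|_q\lc\|f\|_p .
\]
\end{thm}

\begin{thm}\label{lower}
Let $\beta=\dim^1T$, $1\le p\le q\le\infty$, and suppose that the family is effective. If $M_T$ is bounded from $L^p$ to $L^q$, then $\frac{1-\beta}q+d-1\ge\frac dp$.
\end{thm}

Thus in the strip $p\le\frac{d+1}d$ the range of boundedness is determined, apart from the line of equality, for every $T$ and any number of parameters. Theorem \ref{upper} is false in any wider strip (\S\ref{examples}). Let $\mathfrak M_T$ be the global operator, in which the supremum is also taken over all dilates $2^k\Sigma_\tau$, $k\in\mathbb Z$.

\begin{cor}\label{global}
Let $\beta=\dim^1T<\frac{d-1}d$. Then $\mathfrak M_T$ is bounded on $L^p$ for $p>1+\frac\beta{d-1}$. For effective families this fails when $p<1+\frac\beta{d-1}$.
\end{cor}

For example, there are sets of spheres whose Minkowski dimension is arbitrarily close to $\frac{d^2-1}{2d}$ and whose maximal operator is bounded on $L^{(d+1)/d}$. This exponent is below the critical exponent $\frac d{d-1}$ of the classical spherical maximal function.

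\smallskip
\noindent{\it Remark.} We do not determine the bounds outside the strip, nor on the line of equality in \eqref{main}. Some restriction on $\beta$ in Corollary \ref{global} is necessary (\S\ref{examples}), but we do not know the optimal one.

\subsection*{An incidence estimate}
Theorem \ref{upper} does not follow from the usual interpolation between $L^1$ and $L^2$. At frequency $1/\delta$, a ball of parameters of radius $r$ counts as $r/\delta$ hypersurfaces in $L^1$, but as many more in $L^2$. We work directly in the dual space $L^{d+1}$.

Fix a ball $B\subset\R^{d-1}$ and a power of two $r\le1$. Let $X\subset[0,1)^d$ contain at most one point of each dyadic cube of side $r$. We say that smooth functions $\phi_x$, $x\in X$, on $2B$ are {\it well spaced at scale $r$} if, for a fixed $C_0$ and all $x,\tilde x\in X$,
\begin{gather}
\|\phi_x-\phi_{\tilde x}\|_{C^{d+1}(2B)}\le C_0(|x-\tilde x|+r),\label{H1}\\
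|x-\tilde x|\le C_0\big(|\phi_x-\phi_{\tilde x}|+|\nabla(\phi_x-\phi_{\tilde x})|+r\big)\quad\text{on }2B.\label{H2}
\end{gather}
These conditions allow each function to be perturbed independently by $O(r)$. For $z=(z',z_d)\in B\times\R$ let
\[
\mu_\delta(z)=\#\{x\in X:|z_d-\phi_x(z')|\le\delta\}.
\]

\begin{thm}\label{inc}
Let $1\le\theta\le d$, $r^\theta\le\delta\le r$, $N=\#X$ and $k_0=\delta r^{-\theta}N^{\frac{d-\theta}{d-1}}$. For $\eps>0$ and $k\ge\delta^{-\eps}k_0$,
\[
|\{\mu_\delta\ge k\}|\le C\delta^{-\eps}\,\delta N\,k_0^{d-1}k^{-d-1},
\]
where $C$ depends only on $\eps$, $d$, $B$ and $C_0$.
\end{thm}

For $\theta=d$ and $N\approx r^{-d}$ the bound is the volume of $N^dk^{-d-1}$ balls of radius $\delta$. For lines in the plane this is due to Guth, Solomon and Wang \cite{gsw}. An analogue for hyperplanes is in Tammen's thesis \cite{tammen}, and we claim no novelty for that flat case. We take the high--low dichotomy from \cite{gsw}, and the idea of counting incidences inside cells goes back to \cite{cegsw}. Our additional step is to choose the cell size separately for each transversal direction. This handles hypersurfaces which nearly share a submanifold of positive dimension, and it gives the range of $\theta$ needed for $p<q$.

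\subsection*{This paper}
In \S\ref{prelim} we collect facts about $\dim^1$ and prove an almost orthogonality lemma. Theorem \ref{inc} is proved in \S\ref{rich}, and Theorem \ref{upper} is derived from it in \S\ref{strip}. The proof of Theorem \ref{lower}, which uses a theorem of Zahl, is in \S\ref{necessary}. Examples follow in \S\ref{examples}, and the global operator is treated in \S\ref{globalsec}.

\section{Preliminary results}\label{prelim}
An $\ell$-cube is a dyadic cube of side $\ell$, and $N(G,\ell)$ is the least number of balls of radius $\ell$ covering $G$.

\subsection{The dimension profile}\label{dimsec}
Clearly $\cH_\delta\le\cH_{2\delta}\le2\cH_\delta$, and $\cH_\delta$ is subadditive. Hence $\dim^1$ may be computed along dyadic $\delta$, and $\dim^1$ of a finite union is the maximum over the pieces.

\begin{lemma}\label{frostman}
There is a finite set $F\subset T$ with $\cH_\delta(T)\le10\,\delta\,\#F$ such that every ball of radius $\rho\ge\delta$ contains at most $\rho/\delta$ points of $F$.
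\end{lemma}

\begin{proof}
Take $F$ maximal with the second property. Then each point of $T$ lies in a ball of some radius $\rho\ge\delta$ which contains at least $\rho/(2\delta)$ points of $F$. Apply the $5r$-covering lemma to these balls.
\end{proof}

Let $1/C_\delta$ be the least energy of a probability measure on $T$ for the kernel $\min\{1,\delta/|\tau-\tau'|\}$. By \cite{falconer}, almost every projection of $T$ to a line has upper Minkowski dimension $\limsup_{\delta\to0}\log C_\delta/\log(1/\delta)$. Given a cover of $T$, Cauchy--Schwarz shows that every energy is at least $\delta/(2\sum r_\nu)$. The uniform measure on $F$ has energy $O(\log(1/\delta)/\#F)$. So $C_\delta\lc\cH_\delta/\delta\lc C_\delta\log(1/\delta)$, and the two definitions agree.

\subsection{Well spaced graphs}
Let $(\phi_x)_{x\in X}$ be well spaced at scale $r$.

\begin{lemma}\label{count}
Fix $z\in 2B\times\R$, a power of two $\ell\ge r$ and $G\subset\R^{d-1}$. The points $x\in X$ with $|z_d-\phi_x(z')|\le\ell$ and $\nabla\phi_x(z')\in G$ lie in $O(N(G,\ell))$ $\ell$-cubes.
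\end{lemma}

\begin{proof}
By \eqref{H2}, two such points whose gradients lie in one ball of radius $\ell$ are at distance $O(\ell)$.
\end{proof}

\begin{lemma}\label{orth}
Let $\lambda\in[r,1]$ be a power of two and let $0<\rho\le\lambda$. Let $\Theta\in C_c^\infty(\R)$ be supported in $[-R,R]$, where $R\rho\le\lambda$, with $|\Theta|,|\Theta^{(d)}|\le D$. Consider finitely many functions
\[
h_\nu(z)=a_\nu(z')\,\Theta^{(d)}\Big(\frac{z_d-\phi_{x_\nu}(z')}{\rho}\Big),
\]
where $x_\nu\in X$, $a_\nu\in C^\infty_c(2B)$ and $|\partial^\alpha a_\nu|\lc(\lambda/\rho)^{|\alpha|}$ for $|\alpha|\le d$. Let
\[
U_\nu=\{z:z'\in\operatorname{supp}a_\nu,\ |z_d-\phi_{x_\nu}(z')|\le R\rho\}.
\]
Suppose that for each $\lambda$-cube $Q$ the sets $U_\nu$ with $x_\nu\in Q$ overlap at most $D$ times. Then $\|\sum_\nu h_\nu\|_2^2\lc D^3\sum_\nu|U_\nu|$.
\end{lemma}

\begin{proof}
With $\vartheta=|x_\nu-x_{\nu'}|$ we claim that
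\begin{equation}\label{pair}
|\langle h_\nu,h_{\nu'}\rangle|\lc D^2(1+\vartheta/\lambda)^{-d}\,|U_\nu\cap U_{\nu'}| .
\end{equation}
We may assume that $\vartheta/\lambda$ is large. Put $G=\phi_{x_\nu}-\phi_{x_{\nu'}}$ and use $s=z_d-\phi_{x_\nu}(z')$ as a variable. The inner product is
\[
\iint a_\nu\overline{a_{\nu'}}\;\Theta^{(d)}\Big(\frac s\rho\Big)\overline{\Theta^{(d)}\Big(\frac{s+G(z')}\rho\Big)}\,dz'\,ds .
\]
On $U_\nu\cap U_{\nu'}$ we have $|G|\le2\lambda$, so $|\nabla G|\gc\vartheta$ by \eqref{H2}. By \eqref{H1} the vector field $b=\nabla G/|\nabla G|^2$ and its derivatives up to order $d$ are $O(1/\vartheta)$ there. The last factor is $(\rho\,b\cdot\nabla)^d$ applied to $\overline{\Theta((s+G)/\rho)}$. Each integration by parts in $z'$ gains $\lambda/\vartheta$, and \eqref{pair} follows.

Now fix $z\in U_\nu$. By \eqref{H1} and Lemma \ref{count}, the points $x_{\nu'}$ with $z\in U_{\nu'}$ and $\vartheta\le2^i\lambda$ lie in $O(2^{i(d-1)})$ $\lambda$-cubes. Summing \eqref{pair} in $\nu'$ therefore gives $O(D^3|U_\nu|)$.
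\end{proof}

\subsection{A dyadic decomposition}\label{decomp}
Cover $T$ by finitely many small balls and use a partition of unity in $y$. After a rotation it suffices to prove the upper bounds for
\[
A_\tau f(x)=\int f\big(x'-y',x_d-g(y',\tau)\big)\,a(y',\tau)\,dy' .
\]
Here $\tau$ ranges over a closed ball $V\supset T$, and $a\ge0$ is supported where $|y'-y_0'|\le c$. The function $g$ is smooth for $|y'-y'_0|\le10c$, and by the curvature assumption it satisfies there
\begin{equation}\label{curv}
|\nabla_{y'} g(y',\tau)-\nabla_{y'} g(\tilde y',\tau)|\gc|y'-\tilde y'| .
\end{equation}

Fix $\varphi\in C_c^\infty(-\frac14,\frac14)$ with integral $1$ and vanishing moments of orders $1,\dots,d-1$. Then $\psi=\varphi-\frac12\varphi(\cdot/2)$ is the $d$th derivative of a function in $C_c^\infty(-\frac12,\frac12)$. Let $A^j_\tau$ be convolution with
\[
K^j_\tau(y)=a(y',\tau)\,2^j\psi\big(2^j(y_d-g(y',\tau))\big),\qquad j\ge1,
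\]
and define $A^0_\tau$ with $\varphi$ in place of $\psi$. For continuous $f$ we have $A_\tau f=\sum_{j\ge0}A^j_\tau f$ pointwise. We write $M^j_Sf=\sup_{\tau\in S}|A^j_\tau f|$.

\section{Rich points: Proof of Theorem \ref{inc}}\label{rich}
Put $w=\frac{\theta-1}{d-1}\in[0,1]$. Then
\begin{equation}\label{k0}
k_0=(\delta N/r)^{1-w}(\delta r^{-d})^w\ge N^{1-w}\ge1 .
\end{equation}
We may assume that $\eps\le\frac1{d+1}$. We may also assume that $\delta$ is small, since otherwise $N\lc1$ and the trivial bound $|\{\mu_\delta\ge1\}|\lc\delta N$ suffices.

Let $\gamma=1-\eps/2$. Let $K$ be a power of two with $K\approx\delta^{-\kappa}$, where $\kappa<\eps/4$ is chosen at the end. In this section exponents denoted by $C$ depend only on $d$, while implicit constants may depend on $\eps$ and $\kappa$. The letter $L$ stands for factors bounded by a power of $\log(1/\delta)$, the power depending on $\kappa$. For small $\delta$ they are much smaller than $K^{1-\gamma}$.

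\subsection{Choice of the thickness}
Let $\mu_\delta(z)\ge k$. Let $\rho$ be the largest number of the form $\delta K^i\le r$, $i\ge0$, for which
\[
\mu_\rho(z)\ge k(\rho/\delta)^\gamma .
\]
By Lemma \ref{count} and \eqref{k0}, $\mu_r(z)\lc\min\{N,r^{1-d}\}\le k_0r/\delta$. If $K\rho>r$, this gives $k\lc Kk_0(r/\delta)^{1-\gamma}\lc\delta^{-3\eps/4}k_0$, contrary to the hypothesis. Hence $K\rho\le r$, and $\mu_{K\rho}(z)<k(K\rho/\delta)^\gamma$ by maximality.

There are $O(1)$ possible values of $\rho$, so it suffices to prove the following. Let $\delta\le\rho\le r/K$, $1\le k\le N$ and $k_1=k_0\rho/\delta$. Then
\begin{equation}\label{goal}
\Omega=\{\mu_\rho\ge k,\ \mu_{K\rho}\le K^\gamma k\}\quad\text{satisfies}\quad|\Omega|\lc K^C\rho N\,k_1^{d-1}k^{-d-1}.
\end{equation}
Indeed, we apply \eqref{goal} with $k(\rho/\delta)^\gamma$ in place of $k$. The resulting factor $(\rho/\delta)^{d-\gamma(d+1)}$ is at most $1$, and $K^C\lc\delta^{-\eps}$ for small $\kappa$.

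\subsection{Regularization}
Let $\ell_i=\min\{rK^i,1\}$ for $0\le i\le I$, where $I\lc1$ is the first index with $\ell_I=1$. The children of an $\ell_i$-cube are the $\ell_{i-1}$-cubes in it.

For $z\in\Omega$ we prune the set $\{x:|z_d-\phi_x(z')|\le\rho\}$ to a subset $H(z)$ with the following properties, for some powers of two $N_i$ and $b_i$.
\begin{itemize}
\item Each $\ell_i$-cube meeting $H(z)$ contains between $N_i$ and $2N_i$ points of $X$.
\item For $i\ge1$, exactly $b_i$ children of each such cube meet $H(z)$.
\item $\#H(z)\ge k/L$.
\end{itemize}
The first property is obtained by pigeonholing. For the second, take $i=1,\dots,I$ in turn, sort the $\ell_i$-cubes by the dyadic size of their number of occupied children, keep the class with the most points, and discard surplus children.

There are at most $L$ possible sequences $(N_i,b_i)$. So they are constant on a measurable set $\Omega'\subset\Omega$ with $|\Omega'|\ge|\Omega|/L$. For $z\in\Omega'$, every $\ell_i$-cube meeting $H(z)$ contains exactly $n_i=b_1\cdots b_i$ of its points, with $n_0=1$. The number of these cubes is $n_I/n_i\le N/N_i$. Hence
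\begin{equation}\label{Ni}
N_i/n_i\le LN/k,\qquad N_i\le(\ell_i/r)^d .
\end{equation}

\subsection{The branching scales}
By \eqref{H1} and Lemma \ref{count} there is a constant $C_1$ such that, for $z\in\Omega'$ and $0\le e\le d-1$:
\begin{itemize}
\item[$(*)$] At most $C_1K^e$ children of an $\ell_i$-cube contain a point $x\in H(z)$ for which $\nabla\phi_x(z')$ is within $\ell_{i-1}$ of a given $e$-dimensional affine subspace.
\end{itemize}
In particular $b_i\le C_1K^{d-1}$.

For $1\le j\le d-1$ let $i_j$ be the least $i$ with $b_i\ge2C_1K^{j-1}$, if there is one. Suppose that exactly $i_1\le\dots\le i_J$ exist, and put $\lambda_j=\ell_{i_j}$. If $J=0$ then $k\le L$, and \eqref{goal} follows from $|\Omega|\lc\rho N$. So let $J\ge1$.

By construction $b_i\le2C_1K^{\#\{j:\,i_j\le i\}}$. Multiply these bounds over all indices greater than $i$ and use $K^{I-i'}\le K/\ell_{i'}$ for $0\le i'\le I$. This gives
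\begin{equation}\label{growth}
k\lc K^C\,n_i\prod_{j=1}^J\frac1{\max\{\ell_i,\lambda_j\}},\qquad0\le i\le I .
\end{equation}
Finally set
\[
\lambda=\ell_{i_1-1},\qquad\omega=\frac\rho\lambda\le\frac1K,\qquad v=\prod_{j=1}^J\frac{\omega N_{i_j}}{n_{i_j}} .
\]
Since $n_{i_1-1}\lc1$, the set $H(z)$ meets at least $k/L$ different $\lambda$-cubes.

\subsection{Each graph is rich on few caps}
Let $\Omega_x=\{z\in\Omega':x\in H(z)\}$, and let $E_x$ be its projection to $\R^{d-1}$. We claim that
\begin{equation}\label{caps}
N(E_x,\omega)\lc K^C\omega^{1-d}\,v .
\end{equation}

Suppose $\Omega_x\ne\emptyset$. Consider the tuples $(x_1,\dots,x_J)$ in which $x_j\in X$ lies in the same $\lambda_j$-cube as $x$. There are $O(\prod_j N_{i_j})$ of them. To each we associate the map $F=(F_1,\dots,F_J)$ with $F_j=(\phi_{x_j}-\phi_x)/\lambda_j$. By \eqref{H1}, $\|F\|_{C^2}\lc1$. Call the tuple {\it admissible at} $z'$ if
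\[
\max_j|F_j(z')|\le2\omega,\qquad|\nabla F_1\wedge\dots\wedge\nabla F_J|(z')\ge K^{-J}.
\]

Let $z\in\Omega_x$. Choose $x_1,x_2,\dots\in H(z)$ successively, requiring that $\nabla F_j(z')$ have distance at least $1/K$ from the span of the previous gradients. By $(*)$ with $e=j-1$, at least half of the $b_{i_j}$ occupied children consist of allowed choices. So at least $2^{-J}\prod_j n_{i_j}$ tuples are admissible at $z'$.

Now fix a tuple that is admissible at some point $y'$. The smallest singular value of $DF(y')$ is $\gc K^{-J}$. Let $\pi$ be the orthogonal projection to $\ker DF(y')$, which has dimension $d-1-J$. If the tuple is admissible at two points $z',\tilde z'$ within a small multiple of $K^{-J}$ from $y'$, then the mean value theorem gives
\[
|z'-\tilde z'|\lc K^J\omega+|\pi(z'-\tilde z')| .
\]
The points of admissibility are covered by $O(K^C)$ such neighborhoods. Hence the tuple is admissible at $O(K^C\omega^{J+1-d})$ points of any $\omega$-separated set. Double counting on a maximal $\omega$-separated subset of $E_x$ proves \eqref{caps}.

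\subsection{The $L^2$ argument}
For each $\lambda$-cube $Q$ meeting $X$ let $\phi_Q$ be one of the functions $\phi_x$ with $x\in Q$, and put
\[
\iota_Q(z)=\Big(\frac{z'}\omega,\frac{z_d-\phi_Q(z')}\rho\Big).
\]
From each nonempty set $\iota_Q^{-1}(P)\cap\bigcup_{x\in Q}\Omega_x$, where $P$ is a unit lattice cube, select one point $y$. Select also $x(y)\in Q$ with $y\in\Omega_{x(y)}$. We regard points $y$ selected for different $Q$ as distinct.

If $|z'-y'|\lc\omega$, then $\phi_{x(y)}-\phi_Q$ changes by $O(\lambda\omega)=O(\rho)$ between $y'$ and $z'$. Therefore
\begin{equation}\label{compare}
z_d-\phi_{x(y)}(z')=\rho\,\big(\iota_Q(z)-\iota_Q(y)\big)_d+O(\rho).
\end{equation}
In particular, for given $x$ and $z'$ there are $O(1)$ points $y$ with $x(y)=x$ and $|y'-z'|\lc\omega$. By \eqref{caps} the total number of selected points is $O(K^CN\omega^{1-d}v)$.

Let $\eta\ge0$ be a fixed bump function equal to $1$ on $[-1,1]^{d-1}$. Let $\zeta\ge0$ be a bump function equal to $1$ on a large fixed interval. Define
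\[
G_\zeta(z)=\sum_y\eta\Big(\frac{z'-y'}\omega\Big)\,\zeta\Big(\frac{z_d-\phi_{x(y)}(z')}\rho\Big).
\]
By \eqref{compare} the term $y$ equals $1$ on the set from which $y$ was selected. For $z\in\Omega'$, every $\lambda$-cube meeting $H(z)$ thus contributes at least $1$. Hence $G_\zeta\ge k/L$ on $\Omega'$.

Split $\zeta=\zeta_0+\zeta_1$ with $\zeta_0=\zeta*K^{-1}\varphi(\cdot/K)$. Then $\zeta_0$ is supported in $[-K,K]$ and $|\zeta_0|\lc1/K$. Each $x$ accounts for $O(1)$ terms at any point, so on $\Omega$
\[
|G_{\zeta_0}|\lc K^{-1}\mu_{K\rho}\le K^{\gamma-1}k .
\]
This is much smaller than $k/L$. Consequently $|G_{\zeta_1}|\ge k/L$ on $\Omega'$.

The moments of $\zeta_1$ of orders $0,\dots,d-1$ vanish. Thus $\zeta_1=\Theta^{(d)}$, with $\Theta$ supported in $[-K,K]$ and $|\Theta|\lc K^d$. We apply Lemma \ref{orth} with $R=K$, which is allowed since $K\rho\le r\le\lambda$. Each set $U_y$ has measure $O(K\rho\,\omega^{d-1})$. By \eqref{compare}, those belonging to one cube $Q$ overlap $O(K)$ times. So $\|G_{\zeta_1}\|_2^2\lc K^CN\rho v$, and Chebyshev's inequality gives
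\begin{equation}\label{cheb}
|\Omega|\lc K^CN\rho\,v\,k^{-2}.
\end{equation}

\subsection{Estimation of $v$}
We have two bounds for $v$. Since $\lambda\ge r$, the first part of \eqref{Ni} gives
\begin{equation}\label{v1}
v\lc K^C\Big(\frac{\rho N}{rk}\Big)^J .
\end{equation}

For the second, \eqref{growth} with $i=i_j$ gives $n_{i_j}\gc K^{-C}k\,\lambda_j^{\,j}\prod_{j'>j}\lambda_{j'}$. Use the second part of \eqref{Ni} and $\lambda\ge\lambda_1/K$. We obtain
\begin{align*}
v&\lc K^C\Big(\frac\rho{r^dk}\Big)^J\lambda_1^{-J}\prod_{j=1}^J\lambda_j^{d-2j+1}\\
&=K^C\Big(\frac\rho{r^dk}\Big)^J\Big(\prod_{j=1}^J\lambda_j\Big)^{d-1-J}\prod_{2\le j<j'\le J}\frac{\lambda_j}{\lambda_{j'}} .
\end{align*}
The last product is at most $1$. Also $\prod_j\lambda_j\lc K^C/k$, by \eqref{growth} with $i=0$. Hence
\begin{equation}\label{v2}
v\lc K^C\Big(\frac\rho{r^dk}\Big)^Jk^{-(d-1-J)} .
\end{equation}

Take the geometric mean of \eqref{v1} and \eqref{v2} with weights $1-w$ and $w$. By \eqref{k0},
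\[
v\lc K^C(k_1/k)^Jk^{-w(d-1-J)} .
\]
Since $k^{1-w}\le N^{1-w}\le k_1$, we have $k^{-w}\le k_1/k$. Therefore $v\lc K^C(k_1/k)^{d-1}$. Together with \eqref{cheb} this proves \eqref{goal}, and Theorem \ref{inc}. \qed

\section{Estimates in the strip: The role of the dimension profile}\label{strip}
We use the notation of \S\ref{decomp}, with $\delta=2^{-j}$ and $j\ge1$. The next proposition says that a small ball of parameters of radius $r$ costs no more than an interval of length $r$, whatever the value of $m$.

\begin{prop}\label{ball}
Let $1\le p\le\frac{d+1}d$ and $p\le q<\infty$. Suppose that $r\ge\delta$ and $\delta^{d-1-d/p}r^{1/q}\le1$. If $S\subset V$ lies in a ball of radius $r$, then for every $\eps>0$
\begin{equation}\label{ballest}
\|M^j_Sf\|_q\lc_\eps\delta^{-\eps}\,\delta^{d-1-d/p}\,r^{1/q}\,\|f\|_p .
\end{equation}
\end{prop}

\begin{proof}
The hypothesis forces $r=\delta^s$ with $\frac1d\le s\le1$. For fixed $s$, the admissible pairs $(\frac1p,\frac1q)$ lie in the convex hull of
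\[
(1,1),\qquad\big(\tfrac d{d+1},\tfrac d{d+1}\big),\qquad\big(\tfrac d{d+1},\tfrac1{s(d+1)}\big).
\]
The logarithm of the constant in \eqref{ballest} is affine in $(\frac1p,\frac1q)$. After linearizing the supremum, the Riesz--Thorin theorem reduces matters to these three points.

At $(1,1)$ we note that $\sup_{\tau\in S}|K^j_\tau|$ is $O(1/\delta)$ and is supported on a set of measure $O(r)$.

At the other two points $p'=d+1$, and $\theta=(d+1)/q$ satisfies $1\le\theta\le d$ and $r^\theta\le\delta$. We round $r$ down to a power of two, which changes only constants. We may assume that $\delta$, and hence $r$, is small. Now
\[
\|M_S^jf\|_q^q\le r^d\sum_Q\ \sup_{x\in Q,\ \tau\in S}|A^j_\tau f(x)|^q ,
\]
the sum being over $r$-cubes. In each cube choose a point $x$ and a parameter $\tau_x\in S$ which nearly attain the supremum. Put
\[
\phi_x(z')=x_d-g(x'-z',\tau_x),\qquad\sigma_x(z)=a(x'-z',\tau_x)\,\psi\Big(\frac{\phi_x(z')-z_d}\delta\Big),
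\]
so that $A^j_{\tau_x}f(x)=\delta^{-1}\int f\sigma_x$. By duality, \eqref{ballest} follows from
\begin{equation}\label{dual}
\Big\|\sum_xc_x\sigma_x\Big\|_{d+1}^{d+1}\lc_\eps\delta^{-\eps}\,\delta^dr^{-(d-1)\theta}\,\|c\|_{\ell^{q'}}^{d+1}.
\end{equation}

The support of $\sigma_x$ is within $O(1)$ of $x$, and $q'\le d+1$. We may therefore assume that the points $x$ lie in one dyadic cube of fixed small diameter at most $c$. After translations, this cube has a corner at the origin and $y_0'=0$. Let $B=\{|z'|\le2c\}$. Since $|\tau_x-\tau_{\tilde x}|\lc r$, we have \eqref{H1}. By \eqref{curv},
\[
|x'-\tilde x'|\lc|\nabla(\phi_x-\phi_{\tilde x})|+r,\qquad|x_d-\tilde x_d|\lc|\phi_x-\phi_{\tilde x}|+|x'-\tilde x'|+r,
\]
and this gives \eqref{H2}.

There are at most $\delta^{-d}$ points $x$. Sorting the coefficients by dyadic size costs a power of $\log(1/\delta)$, the coefficients below $\delta^d\max|c_x|$ forming a single class. So we may assume that $|c_x|\le1$ on a set $X$ of $N$ points and $c_x=0$ elsewhere, and replace $\|c\|_{q'}^{d+1}$ by $N^{d+1-\theta}$.

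Let $F=\sum_xc_x\sigma_x$. Then $|F|\lc\mu_\delta$. Lemma \ref{orth} with $\lambda=r$ and $\rho=\delta$ gives $\|F\|_2^2\lc\delta N$. We use this where $\mu_\delta<\delta^{-\eps}k_0$. On the $O(\log(1/\delta))$ remaining dyadic level sets of $\mu_\delta$ we use Theorem \ref{inc}. The result is
\[
\|F\|_{d+1}^{d+1}\lc\delta^{-d\eps}\,\delta Nk_0^{d-1}=\delta^{-d\eps}\,\delta^dr^{-(d-1)\theta}N^{d+1-\theta}.
\]
As $\eps$ is arbitrary, this proves \eqref{dual}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $4\alpha>0$ be the difference of the two sides of \eqref{main}; note that \eqref{main} forces $q<\infty$. For small $\delta=2^{-j}$ we can cover $T$ by balls $B_\nu$ of radii $r_\nu\ge\delta$ such that
\[
\delta^{d-1-d/p}\Big(\sum_\nu r_\nu\Big)^{1/q}\le\delta^{2\alpha}.
\]
Each $r_\nu$ then satisfies the hypothesis of Proposition \ref{ball}. Hence
\begin{equation}\label{decay}
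\|M^j_Tf\|_q\le\Big(\sum_\nu\|M^j_{T\cap B_\nu}f\|_q^q\Big)^{1/q}\lc2^{-j\alpha}\|f\|_p .
\end{equation}
For the finitely many other $j$ the kernels are bounded and supported in a fixed ball, so \eqref{decay} is immediate. Now sum in $j$.
\end{proof}

\section{Necessary conditions: Proof of Theorem \ref{lower}}\label{necessary}
We test $M_T$ on a small ball, as in \cite{sww,ahrs}. This requires a lower bound for the union of the thickened hypersurfaces. We use the following result of Zahl \cite[Theorem 1.7]{zahl}.

\smallskip
{\it Let $n\ge1$, let $\mathcal I$ be a compact interval, and let $\mathcal F\subset C^\infty(\mathcal I)$ be bounded in every $C^l$ norm. Suppose that
\begin{equation}\label{tangency}
\inf_{\mathcal I}\sum_{i=0}^n|f^{(i)}-\tilde f^{(i)}|\gc\|f-\tilde f\|_{C^n},\qquad f,\tilde f\in\mathcal F .
\end{equation}
Let $\eps>0$ and let $\delta$ be sufficiently small. Suppose that $F\subset\mathcal F$ has at most $\rho/\delta$ elements in each $C^n$ ball of radius $\rho\ge\delta$. Then
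\[
\Big\|\sum_{f\in F}1_{\{(s,t):\,|t-f(s)|\le\delta\}}\Big\|_{\frac{n+1}n}\le\delta^{-\eps}(\delta\,\#F)^{\frac n{n+1}} .
\]}

By H\"older's inequality, the union of these neighborhoods then has area $\gc\delta^{(n+1)\eps}\,\delta\,\#F$.

\subsection{The union of the hypersurfaces}
Fix $\tau_0\in T$ and a point $y_0\in\Sigma_{\tau_0}$ as in the definition of effectiveness. After a rotation, write the hypersurfaces near $y_0$ as $y_d=g(y',\tau)$. By finite dimensionality there is $D\ge1$ such that each function $v\cdot\partial_\tau g(\cdot,\tau_0)$, $v\ne0$, vanishes at $y_0'$ to order at most $D$.

Let $\Gamma(s)=(s^{w_1},\dots,s^{w_{d-1}})$, where $w_i=W+(D+1)^i$ and $W$ is a large integer. Distinct monomials of degree at most $D$ restrict to distinct powers of $s$ along $\Gamma$. Moreover, a monomial of higher degree than one of these restricts to a higher power. Hence $v\cdot\partial_\tau g(y_0'+\Gamma(s),\tau_0)$ vanishes at $s=0$ to order at most $n=D\max_i w_i$.

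Put $f_{\tau,b}(s)=g(b+\Gamma(s),\tau)$. By compactness and Taylor's formula in $\tau$,
\[
\sum_{i=0}^n|f_{\tau,b}^{(i)}(s)-f_{\tilde\tau,b}^{(i)}(s)|\approx|\tau-\tilde\tau|
\]
for $s$ in a small interval $\mathcal I$ about $0$, for $b$ near $y_0'$, and for $\tau,\tilde\tau$ in a closed ball $V$ about $\tau_0$. So for each such $b$ the family $\{f_{\tau,b}:\tau\in V\}$ satisfies \eqref{tangency}. Finitely many of the balls $V$ cover $T$, and we may therefore assume that $T\subset V$.

Let
\[
U_\delta=\{x:|x'-y_0'|\le c,\ |x_d-g(x',\tau)|\le\delta\text{ for some }\tau\in T\},
\]
where $c$ is small, and where $\mathcal I$ and the range of $b$ are small in terms of $c$. Apply Zahl's theorem to the set given by Lemma \ref{frostman} at scale $C\delta$, with $C$ large. For each $\eps>0$, each $b$, and all sufficiently small dyadic $\delta$, we get
\[
|\{(s,t):s\in\mathcal I,\ (b+\Gamma(s),t)\in U_\delta\}|\ge\delta^\eps\,\cH_\delta(T).
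\]
The threshold for $\delta$ can be taken uniform on a set of $b$ of positive measure. Integrating over this set gives $|U_\delta|\gc\delta^\eps\cH_\delta(T)$.

\subsection{The test function}
Let $0\le f\le1$ be continuous, equal to $1$ on $B(0,C\delta)$ and supported in $B(0,2C\delta)$. Then $M_Tf\gc\delta^{d-1}$ on $U_\delta$. Boundedness from $L^p$ to $L^q$ implies
\[
\delta^{d-1}\big(\delta^\eps\cH_\delta(T)\big)^{1/q}\lc\delta^{d/p}.
\]
We have $\cH_\delta(T)\ge\delta^{1-\beta+\eps}$ along a sequence of dyadic $\delta\to0$. Letting $\eps\to0$ completes the proof. \qed

\section{Examples}\label{examples}
\subsection{Sets with prescribed profile}
Let $1\le n\le m$ and $0<\beta<1$. Regard $\R^n$ as a coordinate subspace of $\R^m$. For large $k$ put
\[
m_k=\big\lceil2^{\frac{k\beta}{n(1-\beta)}}\big\rceil,\qquad T_k=\tau_0+2^{-k}m_k^{-1}\{1,\dots,m_k\}^n,
\]
and let $T=\{\tau_0\}\cup\bigcup_kT_k$.

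\begin{lemma}
We have $\dim^1T=\beta$ and $\dim_MT=\frac{n\beta}{n-(n-1)\beta}$. The Assouad dimension of $T$ is $n$.
\end{lemma}

\begin{proof}
One ball of radius $O(\delta^{1-\beta})$ covers all $T_k$ with $2^{-k}\le\delta^{1-\beta}$, and $O(\delta^{-\beta})$ points remain. Hence $\cH_\delta(T)\lc\delta^{1-\beta}$. If $\delta=2^{-k}/\#T_k$, then a ball of radius $\rho\ge\delta$ contains $O(\rho/\delta)$ points of $T_k$. Thus $\cH_\delta(T)\gc2^{-k}\approx\delta^{1-\beta}$.

For $\delta\le2^{-k}$ we have $N(T_k,\delta)\approx\min\{m_k,2^{-k}/\delta\}^n$. The sum over $k$ is dominated by the term with $2^{-k}/m_k\approx\delta$, which gives the Minkowski dimension. The last assertion holds because $T\subset\tau_0+\R^n$ contains arbitrarily large $n$-dimensional grids.
\end{proof}

For spheres we may take $n=d+1$. As $\beta\uparrow\frac{d-1}d$, the Minkowski dimension tends to $\frac{d^2-1}{2d}$, while $\mathfrak M_T$ is bounded on $L^{(d+1)/d}$.

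Next take $n=2$ and $\beta<\frac12$, so that $s=\dim_MT\in(\beta,1)$. Let $T'$ be the union of $T$ and a subset of a line of Minkowski dimension $s$. Then $T$ and $T'$ have the same Minkowski and Assouad dimensions. But for $1+\frac\beta{d-1}<p<1+\frac s{d-1}$ the operator $M_T$ is bounded on $L^p$, and for an effective family $M_{T'}$ is not.

\subsection{Limits of the theorems}
Let $T$ be a set of centers of unit spheres, and let $f$ be a bump function adapted to the $\delta$-neighborhood of the unit sphere. Then $M_Tf\gc1$ on the $\delta$-neighborhood of $T$. So $L^p\to L^q$ boundedness requires
\begin{equation}\label{shell}
\big(\delta^dN(T,\delta)\big)^{1/q}\lc\delta^{1/p}.
\end{equation}

For a single point this is Littman's condition $q\le dp$ \cite{littman}. If $p>\frac{d+1}d$, then \eqref{main} with $\beta=0$ holds for some $q>dp$. So the strip in Theorem \ref{upper} cannot be widened.

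If $n=d$ and $\beta>\frac{d^2-d}{d^2-d+1}$, then the set constructed above has $\dim_MT>d-1$. By \eqref{shell}, $M_T$ is unbounded on $L^p$ for every finite $p$, although $\dim^1T<1$.

\section{A consequence for the global maximal operator}\label{globalsec}
\begin{proof}[Proof of Corollary \ref{global}]
The negative statement follows from Theorem \ref{lower}. For the positive one we use the bootstrapping argument of Nagel, Stein and Wainger \cite{nsw}. By interpolation with $L^\infty$ we may assume that $1+\frac\beta{d-1}<p\le\frac{d+1}d$.

Work with one patch as in \S\ref{decomp}, and let $M^{j}_{T,k}$ be $M_T^j$ with the kernels dilated by $2^k$. Let $\mathcal B$ be the $L^p$ norm of the global operator of this patch when $k$ is restricted to a finite set. It is finite by Theorem \ref{upper}, and we bound it independently of the set. The terms with $j=0$ are dominated by the Hardy--Littlewood maximal function.

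Let $P_l$ be a smooth Littlewood--Paley projection to frequencies $|\xi|\approx2^l$. For $j\ge1$ the kernels $K_\tau^j$ are supported in a fixed ball, have integral zero, and have gradient $O(4^j)$. Together with \eqref{decay} this gives
\[
\|M^j_{T,k}P_{l-k}\|_{L^p\to L^p}\lc c_{j,l}:=\min\{2^{-j\alpha},4^j2^{-|l|}\}.
\]
So the map $(f_k)\mapsto(M^j_{T,k}P_{l-k}f_k)$ has norm $O(c_{j,l})$ on $L^p(\ell^p)$.

The same map has norm $O(\mathcal B)$ on $L^p(\ell^\infty)$. Indeed, $\sup_k|P_{l-k}f_k|$ is dominated by the Hardy--Littlewood maximal function of $\sup_k|f_k|$. Moreover $|A^j_\tau f|\lc A_\tau(\mathcal M_df)$ at every scale, where $\mathcal M_d$ is the one-dimensional maximal operator in the last variable.

By interpolation the norm on $L^p(\ell^2)$ is $O(c_{j,l}^{p/2}\mathcal B^{1-p/2})$. Take $f_k=\widetilde P_{l-k}f$, where $\widetilde P_l$ is a wider projection with $P_l\widetilde P_l=P_l$, and apply the Littlewood--Paley inequality. Since $\sum_{j,l}c_{j,l}^{p/2}<\infty$, we obtain $\mathcal B\lc1+\mathcal B^{1-p/2}$. Hence $\mathcal B\lc1$.
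\end{proof}

\end{document}
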